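\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\mA}{\mathbb A}
\newcommand{\mP}{\mathbb P}
\newcommand{\mG}{\mathbb G}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcT}{\mathcal T}
\newcommand{\mcU}{\mathcal U}
\newcommand{\mcX}{\mathcal X}
\newcommand{\mcY}{\mathcal Y}
\newcommand{\mcZ}{\mathcal Z}
\newcommand{\Bun}{\operatorname{Bun}}
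\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Multiplicity one for curves over local fields]{Multiplicity one for the group $\GL(n)$ on a curve over a non-Archimedean local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-Archimedean local field of any characteristic, let $X$ be a smooth projective curve over $F$ of genus at least $2$, and let $n\geq2$. The analytic Langlands correspondence studies Hecke operators on square-integrable half-densities on the moduli space of rank $n$ bundles on $X$. We prove that their joint spectrum is simple: every joint eigenspace has dimension at most one, and the eigenfunctions are complete. This is the analogue of the multiplicity one theorem of Piatetski-Shapiro and Shalika.

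The proof constructs an injective Whittaker transform from Schwartz half-densities to functions of divisors on $X$. Under this transform a Hecke operator becomes the addition of a divisor.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setting}
Let $F$ be a non-Archimedean local field with uniformizer $\varpi$ and residue field of order $q$. Let $X$ be a smooth, projective, geometrically connected curve over $F$ of genus $g\geq2$, with canonical bundle $\Omega$. No assumption is made on the characteristic of $F$ or on the reduction of $X$. We write $|X|$ for the set of closed points with separable residue field, and $\mcD_e\subset X^{(e)}(F)$ for the set of divisors of degree $e$ which are sums of distinct points of $|X|$.

Fix $n\geq2$. The geometrically stable bundles on $X$ of rank $n$ and degree $d$ form an $F$-analytic manifold $\mcM^d$. Fix a line bundle $\Lambda$ of positive degree, and let $\mcM$ be the quotient of $\bigsqcup_d\mcM^d$ by $E\mapsto E\otimes\Lambda$. It is a union of finitely many of the $\mcM^d$. Let $L^2(\mcM)$ be its Hilbert space of half-densities.

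For $x\in|X|$ the Hecke operator is
\begin{equation}\label{hecke}
 (H_xf)(E)=\int_{E\subset E',\ E'/E\simeq\mcO_x}f(E').
\end{equation}
It depends, through a positive factor, on a trivialization of $\Omega$ at $x$, which we fix; see Section~\ref{sec-hecke}. For $D=\sum x_i\in\mcD_e$ put $H_D=\prod H_{x_i}$.

\begin{definition}
\begin{enumerate}
\item For $\beta:|X|\to\CC$, let $L^2(\mcM)_\beta$ be the space of $f\in L^2(\mcM)$ such that $H_xf=\beta(x)f$ for all $x\in|X|$.
\item The Schwartz space $\mcS^d$ consists of the half-densities on $\mcM^d$ which are orbital integrals of test sections on the stack of all bundles of rank $n$ and degree $d$ (Section~\ref{sec-bun}). The corresponding space of half-densities on $\mcM$ is denoted by $\mcS$.
\end{enumerate}
\end{definition}

Our aim is to show that $\dim L^2(\mcM)_\beta\leq1$. We first recall the model for this statement, in which $F$ is a finite field.

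\subsection{The classical theorem}
For a curve over a finite field, a cuspidal Hecke eigenfunction on the set of rank $n$ bundles is determined up to a scalar by its eigenvalues \cite{PS,Sha}. The proof has two steps. A cusp form is recovered from its Whittaker function by successive Fourier expansions along the mirabolic subgroup. The Whittaker function is then computed from the eigenvalues by Shintani's formula \cite{Shi}. Drinfeld \cite{D} and Laumon \cite{L} turned the first step into a chain of Fourier transforms over stacks of coherent sheaves; see also \cite{FGV}.

\subsection{Earlier work over local fields}
The operators \eqref{hecke} originate in \cite{BK1} and \cite{Ko}. Etingof, Frenkel and Kazhdan \cite{EFK1} conjectured that their joint spectrum is discrete with finite multiplicities. They proved this for $\PGL(2)$ on $\mP^1$ with parabolic points \cite{EFK2}, and compactness of the Hecke operators for $\PGL(2)$ in higher genus was recently proved in \cite{C}. For $F=\CC$, the conjectures of \cite{EFK1} give multiplicity one, because the eigenfunctions solve irreducible holonomic systems. That argument has no counterpart when $F$ is non-Archimedean.

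The Schwartz space is defined in \cite{BK2}, where the convergence and square integrability of orbital integrals are conjectured. For results in rank two see \cite{BKP,KP}. Over $\CC$, Frenkel \cite{Fr} identified Drinfeld's construction with Sklyanin's separation of variables. This point of view is developed for the analytic correspondence in rank two in \cite{DT,AT}.

\subsection{What is proved here?}
\begin{theorem}\label{main}
\begin{enumerate}
\item For every $f\in L^2(\mcM)$ the integral \eqref{hecke} converges absolutely almost everywhere.
\item For every $\beta:|X|\to\CC$ one has $\dim L^2(\mcM)_\beta\leq1$.
\item The nonzero spaces $L^2(\mcM)_\beta$ are mutually orthogonal. Their algebraic direct sum is $\mcS$, which is dense in $L^2(\mcM)$.
\item If $L^2(\mcM)_\beta$ and $L^2(\mcM)_{\beta'}$ are nonzero and $\beta=\beta'$ outside a finite set, then $\beta=\beta'$.
\end{enumerate}
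\end{theorem}

The main assertion is (2). We prove it first for Schwartz eigenfunctions, so we need (3) as well. None of the conjectures mentioned above is assumed.

\subsection{The Whittaker transform}
Put $\delta=n(n-1)(g-1)$. The next result replaces both steps of the classical proof.

\begin{theorem}\label{whit}
For each $d>n(2g-2)$ there is a linear map $W$ from $\mcS^d$ to the space of functions on $\mcD_{d+\delta}$, with the following properties.
\begin{enumerate}
\item If $Wf$ vanishes on all divisors disjoint from some finite subset of $X$, then $f=0$.
\item If $D\in\mcD_{d+\delta}$ and $D'\in\mcD_e$ are disjoint, then
\[
 W(H_{D'}f)(D)=c(D,D')\,Wf(D+D')\qquad(f\in\mcS^{d+e}),
\]
where $c(D,D')$ is nonzero and independent of $f$.
\end{enumerate}
\end{theorem}

\subsection{Remarks}
We construct $W$ from the Drinfeld--Laumon chain. Between two Fourier transforms, the chain discards those maps from a line bundle to a sheaf of rank $k$ which are not injective. In the geometric theory, the fact that nothing is lost is a deep theorem \cite{FGV,G}. Here every discarded point has a group $\mG_m$ of automorphisms, which acts on test sections with the exponent $-k(n-k)(g-1)$. This exponent is negative, and so a geometric series removes the discarded locus. For the same reason no cuspidality condition appears in Theorem~\ref{main}.

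As in the classical theorem, we use Hecke operators at closed points of all degrees. Twisting by line bundles commutes with them. Hence Theorem~\ref{main} also applies to those $\PGL(n)$-bundles which come from vector bundles.

\subsection{Terminology}
Standard facts are labelled ``Claim'' and come with a short argument or a reference. All stacks are algebraic and locally of finite type over $F$, with affine diagonal. Tensor products of line bundles on stacks are written additively.

\subsection{Plan of the paper}
Part~\ref{part1} constructs $W$. Section~\ref{sec-def} fixes notation, Section~\ref{sec-DL} describes the Fourier transforms, Section~\ref{sec-clean} removes the degenerate maps, and Section~\ref{sec-conv} proves convergence and injectivity. In Part~\ref{part2}, Section~\ref{sec-hecke} completes the proof of Theorem~\ref{whit}, Section~\ref{sec-fam} studies the dependence of $H_D$ on $D$, and Section~\ref{sec-proof} proves Theorem~\ref{main}. We end with some questions.

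\part{Construction of the Whittaker transform}\label{part1}

\section{Definitions and conventions}\label{sec-def}

\subsection{Test sections}
We follow \cite[Section 2]{BK2}, except that we work with orbital integrals instead of coinvariants.

\begin{definition}
Let $\mcX$ be a stack.
\begin{enumerate}
\item A \emph{chart} is a smooth morphism $Z\to\mcX$ from a separated scheme of finite type. Its relative canonical bundle is $\omega_{Z/\mcX}$.
\item A \emph{weight} $\mcF$ is a formal real combination of line bundles on $\mcX$. Applying the absolute value of $F$ to transition functions gives a complex line $|\mcF|_y$ at each $F$-point $y$, with a notion of positivity.
\item A \emph{test section} of weight $\mcF$ is a locally constant, compactly supported section $\Phi$ of $|\mcF+\omega_{Z/\mcX}|$ on $Z(F)$, for some chart $Z$.
\item Its \emph{orbital integral} at $y\in\mcX(F)$ is
\[
 I\Phi(y)=\int_{Z_y(F)}\Phi\in|\mcF|_y,\qquad Z_y=Z\times_{\mcX}y.
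\]
If $\Phi\geq0$, we allow the value $+\infty$.
\end{enumerate}
\end{definition}

Every test section is a linear combination of nonnegative ones. Sections on different charts are added by taking the disjoint union of the charts. Every $F$-point of $\mcX$ lifts to an $F$-point of some chart \cite[Th\'eor\`eme 6.3]{LMB}.

\begin{claim}\label{transfer}
Let $Z,Z'$ be charts. The points of $Z(F)$ whose images lift to $Z'(F)$ form an open set. A test section $\Phi$ supported in this set is the fiber integral of a test section $\widetilde\Phi$ on $Z\times_{\mcX}Z'$. We call the fiber integral $\Phi'$ of $\widetilde\Phi$ on $Z'$ a \emph{transfer} of $\Phi$. If $\Phi\geq0$, one can take $\widetilde\Phi\geq0$, and then $I\Phi'=I\Phi$ everywhere.
\end{claim}
\begin{proof}
On $F$-points a smooth morphism is locally the projection from a product with a ball. This gives openness, and it gives $\widetilde\Phi$ after a finite partition of the support. The last assertion is Tonelli's theorem.
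\end{proof}

Let $\mcX'\subset\mcX$ be a smooth irreducible open substack which contains a variety $\mcX^\circ$ as a dense open substack. Let $\Phi,\Psi$ be test sections on charts $Z_1,Z_2$. Suppose that $Z_2$ maps to $\mcX'$ and that the two weights add up to the canonical bundle on $\mcX'$. We put
\begin{equation}\label{pairing}
 \langle\Phi,\Psi\rangle=\int_{(Z_1\times_{\mcX}Z_2)(F)}\Phi\Psi
 =\int_{\mcX^\circ(F)}I\Phi\cdot I\Psi .
\end{equation}
The equality holds for nonnegative sections, and for all sections with $\langle|\Phi|,|\Psi|\rangle<\infty$. Indeed, the fiber product is smooth, and the preimage of $\mcX^\circ$ in it is Zariski open and dense, hence of full measure.

\subsection{Determinant lines}
Let $\Coh_k^e$ be the stack of coherent sheaves on $X$ of rank $k$ and degree $e$. It is smooth and geometrically irreducible. For $k\geq1$ its regular functions are constant, since the moduli space of semistable bundles is projective.

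For families of sheaves $M_1,M_2$ put $\lambda(M_1,M_2)=\det\RHom(M_1,M_2)$, and let $\chi(M_1,M_2)$ be the Euler characteristic. Both are additive in exact sequences, and Serre duality gives
\begin{equation}\label{serre}
 \lambda(M_1,M_2)\simeq\lambda(M_2\otimes\Omega^{-1},M_1).
\end{equation}
The canonical bundle of $\Coh_k^e$ is $a(M)=\lambda(M,M)$. If $A$ is a formal real combination of vector bundles on $X$, we define $\lambda(A,M)$, $\chi(A,M)$ and $\rk A$ by linearity.

\subsection{Torsion sheaves}
We use the usual local description of the support map $\Coh_0^e\to X^{(e)}$; compare \cite{L}.

\begin{claim}\label{local}
Every $D\in X^{(e)}(F)$ has a Zariski neighbourhood $U$, with an \'etale map to the space $\mA^e$ of monic polynomials, such that
\[
 \Coh_0^e|_U\simeq[(U\times_{\mA^e}\GL_e)/\GL_e].
\]
Here $\GL_e$ acts by conjugation and maps to $\mA^e$ by the characteristic polynomial. Over $U$ the bundle $a(T)$ is trivial. For a given $A$ one can shrink $U$ so that $\lambda(A,T)\simeq(\rk A)\det H^0(T)$.
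\end{claim}
\begin{proof}
As $F$ is infinite, there is a rational function $t$ which is regular, nonzero and \'etale at the geometric points of $D$ and separates them. It embeds every nearby divisor into $\mG_m$. A torsion sheaf $T$ with such a divisor is the same as the space $H^0(T)$ with the operator $t$. Conjugation preserves a volume form, so $a(T)$ is trivial. For the last assertion, trivialize the bundles in $A$ near $D$.
\end{proof}

Thus $X^{(e)}(F)$ has a finite partition into compact open sets over each of which the $F$-points of this chart form an open invariant subset of $\GL_e(F)$.

\subsection{The stack of bundles}\label{sec-bun}
Let $\Bun^d\subset\Coh_n^d$ be the stack of vector bundles. We define $\mcS^d$ to be the space of the $I\Phi$, modulo equality almost everywhere on $\mcM^d$, where $\Phi$ is a test section of weight $\frac12a$ on a chart of $\Bun^d$. On this stack we ignore scalar automorphisms, so the orbital integral at $E$ is taken over $Z_E(F)/F^*$. These integrals converge absolutely almost everywhere by Proposition~\ref{L2} below. By Claim~\ref{transfer}, $\mcS^d$ contains all locally constant, compactly supported half-densities on $\mcM^d$.

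\section{The Drinfeld--Laumon stacks}\label{sec-DL}

\subsection{The stacks and their weights}
Fix $d>n(2g-2)$. For $0\leq k\leq n$ put
\[
 L_k=\Omega^{k-n},\qquad d_k=d+(n-k)(n-k-1)(g-1),\qquad b_k(M)=\lambda(L_k,M).
\]
We write $\Coh_k$ for $\Coh_k^{d_k}$. Note that $L_n=\mcO$ and $d_0=d+\delta$.

\begin{definition}
\begin{enumerate}
\item For $1\leq k\leq n$, let $\mcE_k$ classify pairs $(M,s)$ with $M\in\Coh_k$ and $s:L_k\to M$. Let $\mcY_k\subset\mcE_k$ be the open substack where $s$ is injective.
\item For $0\leq k<n$, let $\mcE_k^\vee$ classify $M\in\Coh_k$ together with an extension of $M$ by $L_{k+1}$.
\item For $m\geq0$, a chart of one of these stacks has \emph{level} $m$ if $H^1(M\otimes\Omega^m)=0$ at all its points. We use the same word for test sections.
\end{enumerate}
\end{definition}

Every chart has some level. Passing to the cokernel of $s$ identifies
\[
 \mcY_k=\mcE_{k-1}^\vee .
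\]
Since $H^1$ is right exact, a chart of $\mcY_k$ which has level $m$ for $\mcE_k$ has level $m$ for $\mcE_{k-1}^\vee$.

Let $Z\to\Coh_k$ be a chart on which $\RHom(L_k,M)$ is represented by a complex $P^0\to P^1$ of trivial vector bundles. The pullback of $\mcE_k$ to $Z$ is the scheme $\ker(P^0\to P^1)$. By Serre duality the pullback of $\mcE_k^\vee$ is $[P^{0*}/P^{1*}]$. We call $\ker(P^0\to P^1)$ and $P^{0*}$ \emph{standard charts}. At level $0$ one may take $P^1=0$. Every test section can be transferred to standard charts of the same level.

The stack $\mcE_k^\vee$ is smooth and irreducible, with canonical bundle $a+b_k$. The level $0$ part of $\mcE_k$ is smooth and irreducible, with canonical bundle $a-b_k$. Stable bundles in $\Coh_k$ have slope greater than $2g-2$. Hence the locus $\mcY_k^\circ\subset\mcY_k$ where $M$ is stable is a nonempty smooth variety of level $0$. The words ``almost everywhere'' and the pairing \eqref{pairing} refer to $\mcY_k^\circ$, both on $\mcE_k$ and on $\mcE_{k-1}^\vee$. Observe that
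\[
 \mcY_1^\circ=X^{(d+\delta)} .
\]

\begin{definition}
For a real combination $A$ of vector bundles put
\[
 \mcF_A=\begin{cases}
 \frac12(a-b_k)+\lambda(A,M)&\text{on }\mcE_k,\\
 \frac12(a+b_k)+\lambda(A,M)&\text{on }\mcE_k^\vee.
 \end{cases}
\]
We write $\mcF$ for $\mcF_A$ with $A=\frac12\mcO$.
\end{definition}

The two definitions give isomorphic weights on $\mcY_k=\mcE_{k-1}^\vee$. Indeed, if $\bar M=M/L_k$, then \eqref{serre} gives
\[
 a(M)-b_k(M)\simeq\lambda(\bar M,M)\simeq a(\bar M)+b_{k-1}(\bar M),
\]
and $\lambda(A,M)$ differs from $\lambda(A,\bar M)$ by a constant line. Sections of weights $\mcF_A$ and $\mcF_{-A}$ can be paired when the second has level $0$. On $\mcY_n$ one has $\mcF=\frac12a$.

\subsection{The Fourier transform}
Fix a nontrivial additive character $\psi$ of $F$ and the self-dual Haar measure. Let $1\leq k<n$, and let $\Phi$ be a test section of weight $\mcF_A$ on a standard chart $P^{0*}$ of $\mcE_k^\vee$. Let $\widehat\Phi$ be its fiberwise Fourier transform, restricted to $\ker(P^0\to P^1)$.

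The relative canonical bundle of $P^{0*}\to\mcE_k^\vee$ is $\omega_{Z/\Coh_k}+\det P^1$, and integration over $P^{0*}$ subtracts $\det P^0$. Since $b_k=\det P^0-\det P^1$, the result $\widehat\Phi$ is a test section of weight $\mcF_A$ on $\mcE_k$. We write $\check\Psi$ for the transform defined by $\psi^{-1}$.

\begin{lemma}\label{plancherel}
Suppose that on $\mcE_k$ every nonnegative section of weight $\mcF_A$ and level $m$ has finite pairing with every nonnegative section of weight $\mcF_{-A}$ and level $0$. Then the same holds on $\mcE_k^\vee$.

Moreover, for any $A$, if $\Psi$ lies on a standard chart with $P^1=0$, then
\[
 \langle\Phi,\Psi\rangle=\langle\widehat\Phi,\check\Psi\rangle
\]
whenever both sides converge absolutely.
\end{lemma}
\begin{proof}
Let $\Phi,\Psi$ lie on standard charts over $Z_1,Z_2$, with $P^1=0$ for the second. At a point of $Z_1\times_{\Coh_k}Z_2$, the complex of the first chart is surjective with kernel $V=\Hom(L_k,M)$. Fourier inversion on $V$ gives
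\[
 \int_{P^{0*}}\Phi(v)\Psi(v|_V)\,dv=\int_V\widehat\Phi(s)\check\Psi(s)\,ds .
\]
Integration over $Z_1\times_{\Coh_k}Z_2$ proves the second assertion.

For the first, bound each section by a nonnegative section on the base times the characteristic function of a lattice. These majorants have nonnegative Fourier transforms. So the identity holds for them by Tonelli's theorem, and its right side is finite.
\end{proof}

\section{Removing the degenerate maps}\label{sec-clean}

Let $1\leq k<n$. For a vector bundle $V$ of rank $k$ put
\[
 w_A(V)=\chi(A,V)-\tfrac12\chi(L_k,V).
\]
By the Riemann--Roch theorem,
\begin{equation}\label{w}
 w_{\mcO/2}(V)=-k(n-k)(g-1),\qquad
 w_{-\mcO/2}(V)=-k(n-k)(g-1)-\chi(\mcO,V).
\end{equation}

\begin{proposition}\label{clean}
Assume that $w_A(V)<0$ for all $V$ of rank $k$ with $\deg V\leq d_k$ and $H^1(V\otimes\Omega^m)=0$. Let $\Phi\geq0$ be a test section on $\mcE_k$ of weight $\mcF_A$ and level $m$. Then there is a test section $\Phi'\geq0$ of the same weight and level, on a chart of $\mcY_k$, such that $I\Phi'=I\Phi$ at every point of $\mcY_k(F)$.
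\end{proposition}
\begin{proof}
Call $(M,s)$ degenerate if $s$ is not injective, that is, if $s$ lands in the torsion of $M$. If the support of $\Phi$ has no degenerate point, we simply shrink the chart. Otherwise let $t$ be the largest length of the torsion of $M$ at a degenerate point of the support. We shall modify $\Phi$ so that only degenerate points with torsion of length less than $t$ remain. Repeating this proves the proposition.

\smallskip
\textit{Step 1: a conical chart.}
Let $\mcT$ classify triples $(V,T,\bar s)$. Here $V$ is a vector bundle of rank $k$ and degree $d_k-t$ with $H^1(V\otimes\Omega^m)=0$, the sheaf $T$ is torsion of length $t$, and $\bar s:L_k\to T$. Let $\mcZ$ classify such a triple together with an extension
\[
 0\longrightarrow V\longrightarrow M\longrightarrow T\longrightarrow0
\]
and a lift $s:L_k\to M$ of $\bar s$.

The stack $\mcZ$ is open in a relative Quot scheme over $\mcE_k$. Since $\Ext^1(V,T)=0$, it is smooth over $\mcE_k$, with relative canonical bundle $-\lambda(V,T)$. The fiber of $\mcZ\to\mcT$ is the vector space $\Ext^1(\operatorname{Cone}(\bar s),V)$. Its points have no automorphisms, because $\Hom(T,V)=0$. So locally on $\mcT$ the stack $\mcZ$ is the kernel of a map of vector bundles.

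Choose a chart $S\to\mcT$ and put $Z=S\times_{\mcT}\mcZ$. We may assume that $Z\subset S\times\mA^r$ is such a kernel, with fiber coordinate $\xi$. Then $Z$ is a chart of $\mcE_k$ of level $m$.

The torsion of $M_\xi$ embeds in $T$. If it has length $t$, then $M_\xi=V\oplus T$, and if moreover $s$ is degenerate, then $\xi=0$. Conversely, every degenerate point with torsion of length $t$ comes from the zero section for some $S$. Such points form a compact subset of the support of $\Phi$. By Claim~\ref{transfer} we can cut out a neighbourhood of this subset and transfer that part of $\Phi$ to $Z$. So we may assume that $\Phi$ lives on $Z$. It remains to move its support off the zero section.

\smallskip
\textit{Step 2: the scaling action.}
For $z\in F^*$ there is an isomorphism $(M_\xi,s_\xi)\to(M_{z\xi},s_{z\xi})$ which is multiplication by $z$ on $V$ and the identity on $T$. Thus $\xi\mapsto z\xi$ is an automorphism of the chart $Z$ over $\mcE_k$, and it preserves orbital integrals.

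By additivity of determinants, the weight
\[
 \mcF_A+\omega_{Z/\mcE_k}=\tfrac12a(M)-\tfrac12b_k(M)+\lambda(A,M)-\lambda(V,T)+\omega_{S/\mcT}
\]
is pulled back from $S$. We compute the exponent with which $z$ acts on it. The exponent is $-kt$ on each of $\lambda(V,T)$ and $\lambda(T,V)$, so the contributions of $\frac12a(M)$ and $-\lambda(V,T)$ cancel. It is zero on $\omega_{S/\mcT}$, since scalar automorphisms of $V$ act trivially on the canonical bundle of $\mcT$. The other two terms contribute $w=w_A(V)$.

Let $\phi\geq0$ be a section of this weight on $S(F)$, and let $\phi_j$ be its pullback multiplied by the characteristic function of the shell $\|\xi\|=q^{-j}$. The element $z=\varpi$ carries $\phi_j$ to $q^{-w}\phi_{j+1}$. Hence
\[
 I\phi_{j+1}=q^{w}I\phi_j .
\]

\smallskip
\textit{Step 3: summation.}
Take for $\phi$ the restriction of $\Phi$ to the zero section. For large $j$ we can write $\Phi=\phi\cdot1_{\|\xi\|\leq q^{-j}}+\Phi_1$, where $\Phi_1\geq0$ vanishes near the zero section. The zero section does not meet the fiber over any point of $\mcY_k(F)$. At such a point, since $w<0$,
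\[
 I\Phi=\sum_{i\geq j}I\phi_i+I\Phi_1=I\Bigl(\frac{\phi_j}{1-q^w}+\Phi_1\Bigr).
\]
The section on the right is supported off the zero section.
\end{proof}

\section{Convergence and injectivity}\label{sec-conv}

\subsection{A perturbed pairing}
On $\mcE_0^\vee$ the weight $\mcF$ lies at the boundary of the range in which the pairing converges. We therefore perturb it first.

\begin{proposition}\label{conv}
Let $C\neq0$ be a vector bundle on $X$, let $m\geq0$, and put $A=\frac12\mcO-\ep C$ with $\ep>0$ sufficiently small. Let $\Phi\geq0$ have weight $\mcF_A$ and level $m$, and let $\Psi\geq0$ have weight $\mcF_{-A}$ and level $0$. Then $\langle\Phi,\Psi\rangle<\infty$ on each $\mcE_k^\vee$ with $0\leq k<n$ and on each $\mcE_k$ with $1\leq k<n$.
\end{proposition}
\begin{proof}
We begin with $\mcE_0^\vee$. Put $N=d+\delta$. The pairing is local over $X^{(N)}(F)$. By Claim~\ref{local}, we may transfer both sections to the vector space $Y=\mathfrak{gl}_N(F)\oplus F^N$ with its action of $\GL_N(F)$. There $\mcF_{-A}$ is $\sigma$ times the canonical bundle, where $\sigma=\frac12-\rk A=\ep\rk C$. We may assume $0<\sigma<1$. The pairing becomes
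\[
 \int_{\GL_N(F)}\int_Y\Phi(y)\Psi(hy)\,|\det h|^\sigma\,dy\,dh .
\]
Bound $\Phi$ and $\Psi$ by multiples of the characteristic function of a dilate $R$ of the standard lattice. Suppose that $h$ lies in the Cartan double coset of a diagonal matrix whose entries have absolute values $\tau_1,\dots,\tau_N$. Then
\[
 \vol(R\cap h^{-1}R)=\vol(R)\prod_{i,j}\min(1,\tau_j/\tau_i)\prod_i\min(1,\tau_i^{-1}).
\]
The measure of the double coset is at most a constant times $\prod_{i,j}\max(1,\tau_i/\tau_j)$. So the pairing is at most a constant times
\[
 \Bigl(\sum_{\tau\in q^{\mathbb Z}}\tau^\sigma\min(1,\tau^{-1})\Bigr)^N<\infty .
\]

Now let $1\leq k<n$. Only finitely many degrees of $V$ occur in Proposition~\ref{clean}, and at level $0$ one has $\chi(\mcO,V)\geq0$. By \eqref{w}, for small $\ep$ that proposition applies to $A$ at level $m$ and to $-A$ at level $0$. It moves both sections to $\mcY_k=\mcE_{k-1}^\vee$ without changing their orbital integrals. Hence the assertion for $\mcE_{k-1}^\vee$ implies the assertion for $\mcE_k$. By Lemma~\ref{plancherel}, this implies the assertion for $\mcE_k^\vee$.
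\end{proof}

\subsection{Removing the perturbation}
Faltings \cite{Fa} proved that for every semistable bundle $M$ on a curve over an algebraically closed field there is a bundle $C\neq0$ with $\RHom(C,M)=0$.

\begin{claim}\label{theta}
For $1\leq k\leq n$ there is a bundle $C\neq0$ on $X$ such that $\RHom(C,M)=0$ for all $M$ in a dense open substack $\mcU_k\subset\Coh_k$ on which $H^1(M)=0$.
\end{claim}
\begin{proof}
Faltings' theorem gives such a bundle over a finite extension of $F$. Let $C$ be its direct image on $X$. Geometrically $C$ is an iterated extension of conjugates of that bundle. Each conjugate has the required property on a nonempty open substack, and $\Coh_k$ is geometrically irreducible.
\end{proof}

\begin{corollary}\label{conv0}
Let $1\leq k<n$. On $\mcE_k$ or $\mcE_k^\vee$, let $\Phi$ be any test section of weight $\mcF$, and let $\Psi$ have weight $\mcF_{-\mcO/2}$ and lie on a chart over $\mcU_k$. Then $\langle|\Phi|,|\Psi|\rangle<\infty$. In particular, $I|\Phi|$ is locally integrable on a dense Zariski open set.
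\end{corollary}
\begin{proof}
The determinant of the differential of $\RHom(C,M)$ is a regular section $\theta$ of $-\lambda(C,M)$ on $\Coh_k$, and it is invertible on $\mcU_k$. Put $A=\frac12\mcO-\ep C$. Then $|\Phi||\theta|^\ep$ is bounded by a test section of weight $\mcF_A$, and $|\Psi||\theta|^{-\ep}$ is a test section of weight $\mcF_{-A}$. Their product is $|\Phi||\Psi|$, so Proposition~\ref{conv} applies.
\end{proof}

\begin{definition}
For $1\leq k\leq n$, let $\mcS(\mcY_k)$ be the space of orbital integrals of test sections of weight $\mcF$ on $\mcY_k$, modulo equality almost everywhere.
\end{definition}

\begin{proposition}\label{fourier}
For $1\leq k<n$, the rule $I\Phi\mapsto I\widehat\Phi$ defines an injective linear map
\[
 \mathsf F_k:\mcS(\mcY_{k+1})\longrightarrow\mcS(\mcY_k).
\]
\end{proposition}
\begin{proof}
By \eqref{w} and Proposition~\ref{clean}, $I\widehat\Phi$ belongs to $\mcS(\mcY_k)$. We must show that $I\Phi=0$ if and only if $I\widehat\Phi=0$.

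Let $\Psi$ run through the test sections of weight $\mcF_{-\mcO/2}$ on standard charts over $\mcU_k$ with $P^1=0$. Then $\check\Psi$ runs through the same class of sections on $\mcE_k$. On both sides, their orbital integrals include all locally constant sections with compact support in a fixed dense Zariski open set. By Corollary~\ref{conv0} and Lemma~\ref{plancherel},
\[
 \int I\Phi\cdot I\Psi=\int I\widehat\Phi\cdot I\check\Psi .
\]
A locally integrable section is determined almost everywhere by these integrals.
\end{proof}

\subsection{The two ends of the chain}
Let $Z$ be a chart of $\Bun^d$. Let $\pi:\mP_Z\to Z$ be the projective scheme of lines $\ell\subset H^0(E_z)$. It maps to $\mcY_n$ by sending $(z,\ell)$ to $E_z\otimes\ell^{-1}$ with its tautological section. This map is the base change of $Z\to\Bun^d$ after scalar automorphisms are removed. So $\mP_Z$ is a chart, and its fiber over $(E,s)$ is $Z_E/\mG_m$.

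If $\Phi$ has weight $\frac12a$, then $\pi^*\Phi$ is a test section of weight $\mcF$, and
\[
 I(\pi^*\Phi)(E,s)=I\Phi(E).
\]
Since $\mcY_n^\circ(F)$ is a bundle of projective spaces over $\mcM^d$, we obtain an injection $\pi^*:\mcS^d\to\mcS(\mcY_n)$.

\begin{proposition}\label{L2}
For every degree $d$ and every test section $\Phi$ of weight $\frac12a$ on $\Bun^d$, one has $I|\Phi|\in L^2(\mcM^d)$.
\end{proposition}
\begin{proof}
We may assume that $\Phi\geq0$. After twisting by a power of $\Lambda$, we may assume that $d>n(2g-2)$ and $H^1(E_z)=0$ on $Z$. Then $\pi$ is smooth, with relative canonical bundle $-b_n$. Choose a positive, locally constant relative density $\mu$ of mass one on each fiber.

Take $C$ from Claim~\ref{theta} with $k=n$. Scalars act trivially on $\lambda(C,E)$, since $\chi(C,E)=0$. Choose a positive, locally constant section $\rho$ of $|\lambda(C,E)|$ on the support of $\Phi$. With $A=\frac12\mcO-\ep C$, the sections $\pi^*(\Phi\rho^{-\ep})$ and $\mu\,\pi^*(\Phi\rho^\ep)$ have weights $\mcF_A$ and $\mcF_{-A}$. By the Cauchy--Schwarz inequality on each orbit,
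\[
 \int_{\mcM^d}(I\Phi)^2\leq\int_{\mcM^d}I(\Phi\rho^{-\ep})\,I(\Phi\rho^{\ep})
 =\bigl\langle\pi^*(\Phi\rho^{-\ep}),\ \mu\,\pi^*(\Phi\rho^\ep)\bigr\rangle .
\]
This is finite by Proposition~\ref{conv} for $\mcY_n=\mcE_{n-1}^\vee$.
\end{proof}

\begin{lemma}\label{bottom}
Let $\Phi$ be a test section of weight $\mcF$ on $\mcY_1$. Then $I\Phi$ converges absolutely at every point of $\mcD_{d+\delta}$, and it is locally constant there.
\end{lemma}
\begin{proof}
By Claim~\ref{local}, the weight $\mcF=\frac12(a+b_0+b_n)$ on $\mcY_1=\mcE_0^\vee$ is isomorphic to the canonical bundle, locally over $X^{(d+\delta)}$. So $\Phi$ becomes a locally constant, compactly supported density on its chart $Z$.

The map $Z\to X^{(d+\delta)}$ is smooth over the \'etale divisors. For such a divisor $D$, the scheme $Z_D$ is the dense open part of the fiber on which the extension of $\mcO_D$ by $L_1$ is a line bundle. Hence, over $\mcD_{d+\delta}$, $I\Phi$ is the direct image of $\Phi$ under a submersion.
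\end{proof}

\begin{definition}
Put $W=\mathsf F_1\circ\dots\circ\mathsf F_{n-1}\circ\pi^*$. We identify $Wf$ with its locally constant representative on $\mcD_{d+\delta}$. Choosing a basis of each line $|\mcF|_D$, we regard it as a function.
\end{definition}

The map $W$ is injective. The divisors in $\mcD_{d+\delta}$ which avoid a given finite set have full measure in $X^{(d+\delta)}(F)$. This proves Theorem~\ref{whit}(1).

\part{Hecke operators and multiplicity one}\label{part2}

\section{Hecke operators and the Whittaker transform}\label{sec-hecke}

\subsection{The correspondence}
Fix $D\in\mcD_e$. A prime will mark the stacks of Section~\ref{sec-DL} attached to $d+e$ instead of $d$. Let $\mcH_k$ classify inclusions $M\subset M'$, where $M\in\Coh_k$ and $T=M'/M$ is an invertible $\mcO_D$-module. The projection $\mcH_k\to\Coh'_k$ is projective.

The other projection $p:\mcH_k\to\Coh_k$ is smooth, since $\mcH_k$ is the stack of extensions of $T$ by $M$. Up to a constant line, $\omega_p=\lambda(T,M)$. By \eqref{serre}, the trivialization of $\Omega|_D$ gives $\lambda(M,T)\simeq\lambda(T,M)$ and $\lambda(L_k,T)\simeq\lambda(L_n,T)$. The line $\lambda(T,T)$ is constant. After trivializing the constant lines at each point of $D$, we obtain
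\begin{equation}\label{iso}
 \tfrac12a(M')\simeq\tfrac12a(M)+\omega_p,\qquad
 \mcF(M')\simeq\mcF(M)+\omega_p ,
\end{equation}
where $\mcF$ is the weight on $\mcE_k$.

For $k=n$, the first isomorphism gives \eqref{hecke} its meaning; compare \cite[Theorem 1.1]{EFK1}. Integration along the other projection defines the formal adjoint $H_x^*$.

\begin{claim}\label{commute}
\begin{enumerate}
\item The operators $H_x$ and $H_x^*$ preserve $\mcS$ and are adjoint on it.
\item For $x\neq y$, the operator $H_x$ commutes with $H_y$ and $H_y^*$. The operator defined by $\mcH_n$ is $H_D$.
\end{enumerate}
\end{claim}
\begin{proof}
Over vector bundles both projections are smooth and projective. So the pullback of a test section along one projection is a test section with respect to the other. Its orbital integral is the required Hecke integral. Adjointness follows from Fubini's theorem and Proposition~\ref{L2}. Part (2) also follows from Fubini's theorem, since the isomorphisms \eqref{iso} are assembled from the formal neighbourhoods of the points of $D$.
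\end{proof}

\subsection{Hecke operators along the chain}
Let $\widetilde\mcH_k$ classify a point of $\mcH_k$ together with $s:L_k\to M$. The map $\widetilde\mcH_k\to\mcE_k'$ given by $(M',s)$ is projective, and the map $\widetilde\mcH_k\to\mcE_k$ given by $(M,s)$ is smooth.

Let $\Phi$ be a test section of weight $\mcF$ on a chart $Z'$ of $\mcE_k'$. Then $Z'\times_{\mcE_k'}\widetilde\mcH_k$ is a chart of $\mcE_k$. By \eqref{iso}, the pullback of $\Phi$ to it is a test section of weight $\mcF$, which we denote by $H_D\Phi$. If $Z'$ maps to $\mcY_k'$, the new chart maps to $\mcY_k$.

For $\Phi\geq0$ and every $(M,s)\in\mcY_k^\circ(F)$, Tonelli's theorem gives
\begin{equation}\label{HI}
 I(H_D\Phi)(M,s)=\int_{M\subset M'}I\Phi(M',s).
\end{equation}
The integral is over locally free $M'$; the other extensions contribute a set of measure zero.

\begin{claim}\label{well}
The rule $I\Phi\mapsto I(H_D\Phi)$ defines a map $H_D:\mcS(\mcY'_k)\to\mcS(\mcY_k)$. For $k<n$, the same rule computes this map when $\Phi$ lives on a chart of $\mcE_k'$.
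\end{claim}
\begin{proof}
Let $k\geq2$. The map to $(M',s)$ is smooth over the locus where $M'$ is locally free and $s$ vanishes nowhere on $D$. Its fibers there are Weil restrictions of $\mP^{k-2}$. The preimage of this locus is dense in the correspondence over $\mcY_k^\circ$. So changing $I\Phi$ on a null set changes \eqref{HI} on a null set.

For $k=1$, the only locally free $M'$ is $M(D)$. Thus \eqref{HI} reads
\begin{equation}\label{shift}
 I(H_D\Phi)(D_1)=c\cdot I\Phi(D_1+D),
\end{equation}
with $c\neq0$ depending only on $D_1$ and $D$. If $I\Phi$ vanishes almost everywhere, it vanishes at all \'etale divisors by Lemma~\ref{bottom}. Then \eqref{shift} vanishes almost everywhere.

The last assertion follows from \eqref{HI}, because the equality in Proposition~\ref{clean} holds at every point.
\end{proof}

\begin{proposition}\label{intertwine}
For $1\leq k<n$ one has $\mathsf F_k\circ H_D=c\,H_D\circ\mathsf F_k$ with a constant $c>0$.
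\end{proposition}
\begin{proof}
Let $\Phi$ live on a standard chart $P^{0*}$ of $\mcY'_{k+1}$ over $Z'\to\Coh'_k$. Thus $P^0\to P^1$ represents $\RHom(L_k,M')$. Put $Z=Z'\times_{\Coh'_k}\mcH_k$.

In an extension of $M'$ by $L_{k+1}$, the subsheaves containing $L_{k+1}$ correspond to the subsheaves of $M'$. Hence the part of $\widetilde\mcH_{k+1}$ over $\mcY'_{k+1}$ is
\begin{equation}\label{corr}
 \mcH_k\times_{\Coh'_k}\mcY'_{k+1},
\end{equation}
and its map to $\mcY_{k+1}$ restricts the extension from $M'$ to $M$. So $H_D\Phi$ is the pullback of $\Phi$ to $Z\times_{Z'}P^{0*}$.

Put $P=\Hom(L_k,T)$. Locally on $Z$, the morphism $\RHom(L_k,M')\to P$ is given by a map $P^0\to P$. Therefore
\[
 \RHom(L_k,M)\simeq[\,P^0\longrightarrow P^1\oplus P\,].
\]
The first term is the same as before. Thus $Z\times_{Z'}P^{0*}$ is, locally on $Z$, a standard chart of $\mcY_{k+1}$. The transform of $H_D\Phi$ is obtained by pulling back the Fourier transform of $\Phi$ and restricting it to $\ker(P^0\to P^1\oplus P)$. This kernel is the chart of $H_D\widehat\Phi$, and $H_D\widehat\Phi$ is the same pullback.

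It remains to compare the identifications of weights. One uses \eqref{iso} in rank $k+1$ and the other uses it in rank $k$. Their ratio is a power of the absolute value of an invertible regular function on the stack \eqref{corr}. This stack is a tower of vector bundle stacks over $\Coh_k\times B\Aut(\mcO_D)$. So the function comes from $\Coh_k$ and is constant.
\end{proof}

By \eqref{HI} with $k=n$, the map $\pi^*$ commutes with $H_D$. Proposition~\ref{intertwine} and \eqref{shift} now give the formula of Theorem~\ref{whit}(2) almost everywhere. By Lemma~\ref{bottom} it holds at all the stated divisors. This completes the proof of Theorem~\ref{whit}.

\begin{corollary}\label{symmetry}
Put $N_0=n(2g-2)+\delta$. Let $N,N'>N_0$, and let $D\in\mcD_N$ and $D'\in\mcD_{N'}$ be disjoint. There is a constant $c\neq0$ such that
\[
 W(H_Df)(D')=c\,W(H_{D'}f)(D)\qquad\text{for all }f\in\mcS^{N+N'-\delta}.
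\]
\end{corollary}
\begin{proof}
Each of the two functionals is a nonzero multiple of $f\mapsto Wf(D+D')$.
\end{proof}

\section{Hecke operators in families}\label{sec-fam}

We use the density theorem for $\GL_e(F)$: a locally constant, compactly supported function whose regular semisimple orbital integrals vanish is annihilated by every invariant distribution. In characteristic zero this is due to Harish-Chandra \cite{HC}. In positive characteristic, characters are locally integrable \cite{Le}, so such a function has trace zero in every irreducible representation. The conclusion then follows from \cite[Theorem B]{Ka}.

\begin{proposition}\label{family}
Let $f\in\mcS$.
\begin{enumerate}
\item For each $e\geq1$, the $H_Df$ with $D\in\mcD_e$ span a finite-dimensional space.
\item Let $x\in|X|$. If $y\in|X|$ is sufficiently close to $x$ in $\mcD_{\deg x}$, then $H_yf=c(x,y)H_xf$, where $c(x,y)>0$ is independent of $f$.
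\item Let $D_0\in\mcD_m$, $m\geq1$. If $H_Df=0$ for all $D\in\mcD_{nm}$, then $f=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $f=I\Phi$, where $\Phi$ lives on a chart $Z'$ of $\Bun^{d+e}$. Let $Q\to Z'$ be the Quot scheme of subsheaves $E\subset E'$ of colength $e$. It is projective over $Z'$. The map
\[
 Q\longrightarrow\Bun^d\times\Coh_0^e,\qquad(E\subset E')\longmapsto(E,\ T=E'/E),
\]
is smooth, with relative canonical bundle $\omega_{Z'/\Bun^{d+e}}+\lambda(T,E)$.

Partition $X^{(e)}(F)$ as after Claim~\ref{local}, and work over one piece. There $a(T)$ is trivial, and $dt$ trivializes $\Omega$ near the support of $T$. So $\frac12a(E')\simeq\frac12a(E)+\lambda(T,E)$, and the pullback of $\Phi$ to $Q$ is a test section of weight $\frac12a(E)$ on $\Bun^d\times\Coh_0^e$. Transfer it to a product of charts. We obtain a finite sum
\[
 \sum_i\Phi_i\otimes\varphi_i ,
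\]
where the $\Phi_i$ are test sections on $\Bun^d$ and the $\varphi_i$ are test functions on $\GL_e(F)$.

Let $T$ be a direct sum of sheaves $\mcO_x$ with $x\in|X|$. It corresponds to a semisimple conjugacy class with reductive centralizer. Write $O_T$ for the integral over this class. Restriction to the closed substack $\Bun^d\times B\Aut(T)$ commutes with transfer, and charts of this substack are also charts of $\Bun^d$. We restrict and take orbital integrals on $\Bun^d$; these converge by Proposition~\ref{L2}. The product of charts gives
\begin{equation}\label{OT}
 \sum_iO_T(\varphi_i)\,I\Phi_i .
\end{equation}
For $T=\mcO_D$ with $D\in\mcD_e$, the chart $Q$ gives $H_Df$, up to a positive factor depending only on $D$. This proves (1). It also proves (2), because regular semisimple orbital integrals are locally constant.

For (3) take $e=nm$ and the piece containing $nD_0$. After regrouping the sum, we may assume that the $I\Phi_i$ in \eqref{OT} are linearly independent. The hypothesis then says that all regular semisimple orbital integrals of each $\varphi_i$ vanish. By the density theorem, \eqref{OT} vanishes for $T=\mcO_{D_0}^{\oplus n}$.

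For this $T$, the only possible subsheaf is $E=E'(-D_0)$. So the restriction of $Q$ is $Z'$ itself, and \eqref{OT} is a nowhere vanishing multiple of $f(E(D_0))$. Hence $f=0$.
\end{proof}

\begin{corollary}\label{normal}
All the operators $H_x$ and $H_y^*$ commute on $\mcS$.
\end{corollary}
\begin{proof}
By Claim~\ref{commute}, only $H_x$ and $H_x^*$ need to be considered. Given $f$, choose $y\neq x$ so close to $x$ that Proposition~\ref{family}(2) applies both to $f$ and to $H_x^*f$. Then $H_yH_x^*f=H_x^*H_yf$ gives $H_xH_x^*f=H_x^*H_xf$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

Choose an \'etale divisor $D_0$ such that $N=n\deg D_0>N_0$. We regard an element of $\mcS$ as a periodic sequence of components in the spaces $\mcS^d$. It vanishes if its components of large degree vanish.

\subsection{Finite-dimensional invariant subspaces}
\begin{lemma}\label{finite}
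Every $f\in\mcS$ lies in a finite-dimensional subspace of $\mcS$ which is stable under all $H_x$ and $H_x^*$.
\end{lemma}
\begin{proof}
Consider the finite linear combinations $\sum c_DH_D$, with all $D$ of the same degree, which annihilate $f$. Let $\mcS_f$ be their common kernel. It contains $f$, it is graded by degree, and it is stable by Corollary~\ref{normal}. There are finitely many graded pieces. Each is a subspace of $\mcS^{N+N'-\delta}$ for some $N'>N_0$, and we show that it is finite-dimensional.

By Proposition~\ref{family}(1), there are finitely many $D_i\in\mcD_N$ such that the $H_{D_i}f$ span all the $H_Df$ with $D\in\mcD_N$. Choose $D_j'\in\mcD_{N'}$ in the same way. Let $h$ belong to our graded piece, and suppose that the finitely many numbers
\[
 W(H_{D'_j}h)(D_i)
\]
are zero. By the definition of $\mcS_f$, we have $W(H_{D'}h)(D_i)=0$ for every $D'\in\mcD_{N'}$. By Corollary~\ref{symmetry}, $W(H_{D_i}h)$ vanishes on all divisors disjoint from $D_i$. So $H_{D_i}h=0$ by Theorem~\ref{whit}(1).

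Using the definition of $\mcS_f$ again, we get $H_Dh=0$ for all $D\in\mcD_N$. Proposition~\ref{family}(3) gives $h=0$.
\end{proof}

The inner product is positive definite on $\mcS\subset L^2(\mcM)$. On each subspace given by Lemma~\ref{finite}, the $H_x$ are commuting normal operators. Hence $\mcS$ is the orthogonal direct sum of its joint eigenspaces $\mcS_\beta$, and $H_x^*$ acts on $\mcS_\beta$ by $\overline{\beta(x)}$.

\subsection{Schwartz eigenfunctions}
\begin{lemma}\label{one}
One has $\dim\mcS_\beta\leq1$.
\end{lemma}
\begin{proof}
Suppose that $\mcS_\beta\neq0$, and extend $\beta$ multiplicatively to divisors. By Proposition~\ref{family}(3), there is $D\in\mcD_N$ with $\beta(D)\neq0$. We claim that the functional $f\mapsto Wf(D)$ is injective on $\mcS_\beta$.

Let $N'>N_0$, and let $D'\in\mcD_{N'}$ be disjoint from $D$. Apply Corollary~\ref{symmetry} to the component of $f\in\mcS_\beta$ of degree $N+N'-\delta$. It gives
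\[
 \beta(D)\,Wf(D')=c\,\beta(D')\,Wf(D).
\]
If $Wf(D)=0$, then $Wf(D')=0$ for all such $D'$. By Theorem~\ref{whit}(1), the component of $f$ of degree $N'-\delta$ vanishes. This holds for every $N'>N_0$, so $f=0$.
\end{proof}

\subsection{Square-integrable eigenfunctions}
Let $h\in L^2(\mcM)$, and let $f=I\Phi$ with $\Phi\geq0$. By Tonelli's theorem and Proposition~\ref{L2},
\[
 \int_{\mcM}H_x|h|\cdot f=\int_{\mcM}|h|\cdot H_x^*f<\infty .
\]
We may take for $f$ any nonnegative, locally constant, compactly supported half-density. This proves part (1) of the theorem. By Fubini's theorem it also gives $(H_xh,f)=(h,H_x^*f)$ for all $f\in\mcS$.

Now let $h\in L^2(\mcM)_\beta$. The last identity shows that $h$ is orthogonal to $\mcS_\gamma$ for every $\gamma\neq\beta$. The space $\mcS=\bigoplus_\gamma\mcS_\gamma$ is dense and $\mcS_\beta$ is finite-dimensional, so $h\in\mcS_\beta$. Thus $L^2(\mcM)_\beta=\mcS_\beta$, and parts (2) and (3) follow.

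Finally, let $\beta,\beta'$ be as in part (4), and let $x\in|X|$. By Proposition~\ref{family}(2), all $y$ close to $x$ satisfy $\beta(y)=c(x,y)\beta(x)$ and $\beta'(y)=c(x,y)\beta'(x)$. There are infinitely many such $y$. Hence $\beta(x)=\beta'(x)$. \qed

\section{Questions}

\begin{enumerate}
\item Theorem~\ref{main} does not say which $\beta$ occur. Can one describe the image of $W$ directly in terms of functions of divisors?
\item For which curves do the operators at $F$-rational points alone have simple joint spectrum?
\item Does the construction of $W$ extend to bundles with level structure, and hence to curves of genus $0$ and $1$?
\end{enumerate}

\end{document}
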